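\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\pa}{\partial}
\newcommand{\te}{\theta}
\newcommand{\ep}{\epsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\nq}{{\neq}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bq}{{\mathbf q}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
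\allowdisplaybreaks

\title[Phase Transition in the Agent-Based Vicsek Model]{Phase Transition in the Agent-Based Vicsek Model with Finitely Many Neighbors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the stationary law of $N$ noisy Vicsek agents on the two-dimensional torus. Each agent aligns with its $k$ nearest neighbors, or with the agents in a disc that contains $m$ of them on average, and $k,m$ stay fixed as $N\to\infty$. For the nearest-neighbor rule we prove, for every $k\ge1$ and every speed, that a continuous flocking transition occurs exactly when the alignment strength is twice the noise. For small noise, long-range order holds at every larger alignment strength. For the metric rule we establish the density-dependent critical line when the speed or $m$ is large. This carries the transition proved by Gu and He \cite{GuHe} for the kinetic equation to the agents themselves. We also bound the subcritical polarization uniformly in the size of the domain.
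\end{abstract}
\maketitle

\section{Introduction}
Field observations indicate that a starling responds to only six or seven neighbors, and yet thousands of birds share one direction of flight \cite{Ballerini}. Vicsek et al. \cite{Vicsek} proposed that such order results from a phase transition. They simulated locally aligning agents until the statistics became steady, and found that the mean velocity vanishes above a critical noise and is nonzero below it. Motivated by the alignment of fibroblasts, Gu and He \cite{GuHe} proved a counterpart of this observation for a kinetic equation. Our aim is to prove it for the object that the simulations sample, namely the stationary law of the agents.

We consider the stochastic system
\begin{align}\label{micro}
\begin{cases}
d\bx^i=v\,\bp(\te^i)\,dt,\qquad \bp(\te):=(\cos\te,\sin\te),\\
\displaystyle d\te^i=\kappa\sum_{j\ne i}A_{ij}\sin(\te^j-\te^i)\,dt+\sqrt{2\nu}\,dB^i_t,\qquad i\in\{1,\dots,N\}.
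\end{cases}
\end{align}
Here, the positions lie in $\Omega=\mathbb R^2/\mathbb Z^2$, the headings lie in $\mathbb T=\mathbb R/2\pi\mathbb Z$, and the $B^i$ are independent Brownian motions. The constants $v,\kappa,\nu>0$ are the speed, the alignment strength and the noise strength. The weights depend on the current positions through one of three rules. Unspecified weights, including $A_{ii}$, are zero.
\begin{itemize}
\item[\bf(T)] \emph{Topological rule.} $A_{ij}=1/k$ if $j$ is one of the $k$ nearest neighbors of $i$. Ties are broken by label.
\item[\bf(M)] \emph{Metric rule.} $A_{ij}=1/n_i$ if $|\bx^i-\bx^j|\le R$. Here $\pi R^2N=m$, and $n_i$ counts the agents within distance $R$ of $\bx^i$, including $i$.
\item[\bf(A)] \emph{Additive rule.} $A_{ij}=\Phi(\bx^j-\bx^i)/N$, with $\Phi$ bounded and Borel and $\int\Phi=1$.
\end{itemize}
The integer $k\ge1$, the number $m>0$ and the function $\Phi$ do not depend on $N$. Rule (A) is the system of \cite{GuHe} with the sine interaction and constant speed. The \emph{local rules} (T) and (M) are our main concern. Their interaction range is of order $N^{-1/2}$, the distance between adjacent agents.

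From now on time is measured in units of $\nu^{-1}$, which replaces $(v,\kappa,\nu)$ by $(V,K,1)$, where
\[
V:=v/\nu,\qquad K:=\kappa/\nu .
\]
Thus $V$ is the persistence length of an isolated agent. For each $N$, the system has a unique stationary law $\pi_N$ and converges to it from every initial configuration (see Section \ref{sec:stat}). The empirical measure and the polarization are
\[
\mu:=\frac1N\sum_i\delta_{(\bx^i,\te^i)},\qquad \bM:=\frac1N\sum_i\bp(\te^i).
\]

The kinetic equation associated with \eqref{micro} is
\begin{align}\label{kin}
\pa_tf+V\bp\cdot\nabla_\bx f+K\pa_\te\big(f\,U[f]\cdot\bp^\perp\big)=\pa_\te^2f,\qquad \bp^\perp:=(-\sin\te,\cos\te).
\end{align}
We normalize $d\te$ to have mass one, so that the disordered state is $f\equiv1$. Let $\rho[f]=\int f\,d\te$, $J[f]=\int\bp f\,d\te$ and $u=J/\rho$, with $u=0$ where $\rho=0$. For rule (A), $U[f](\bx)=\int\Phi(\mathbf y-\bx)J(\mathbf y)\,d\mathbf y$. For the local rules, $U[f]=\gamma(\rho)u$, where $\gamma\equiv1$ for (T) and
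\begin{align}\label{Gamma}
\gamma(\rho)=\Gamma(m\rho),\qquad \Gamma(s):=1-\frac{1-e^{-s}}{s}=1-\int_0^1e^{-st}dt
\end{align}
for (M). This factor is obtained in \cite{BBI} under the assumption of molecular chaos.

Spatially homogeneous solutions of \eqref{kin} with unit mass satisfy
\begin{align}\label{hom}
\pa_tg+\widetilde K\pa_\te\big(g\,J[g]\cdot\bp^\perp\big)=\pa_\te^2g,
\end{align}
where $\widetilde K=K$ for (T) and (A), and $\widetilde K=\Gamma(m)K$ for (M). Let $r=r(\widetilde K)$ be the largest root of $r=I_1(\widetilde Kr)/I_0(\widetilde Kr)$, with $I_0,I_1$ the modified Bessel functions. Then $r=0$ for $\widetilde K\le2$, $r>0$ for $\widetilde K>2$, and $r\sim(\widetilde K-2)^{1/2}$ as $\widetilde K\downarrow2$. Frouvelle and Liu \cite{FL} showed that the stable equilibria of \eqref{hom} form the set
\[
\cS:=\Big\{e^{\widetilde Kr\cos(\te-\alpha)}\big/I_0(\widetilde Kr):\ \alpha\in\mathbb T\Big\}.
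\]
It is the single point $1$ if $\widetilde K\le2$, and a circle of flocks otherwise.

Gu and He \cite{GuHe} used enhanced dissipation to prove that solutions of \eqref{kin} with rule (A) approach the equilibria of \eqref{hom} when $\nu$ is small and $\kappa\le\nu^{5/6+}$. For related local kinetic equations, the stability of homogeneous states is studied in \cite{MSW,BF}. Kinetic equations have been derived from the agents on bounded time intervals when the number of neighbors diverges; see \cite{BCC} for mean-field interactions, \cite{Diez} for moderate interactions and \cite{DP} for rank-based ones. For a fixed number of neighbors, the derivations in \cite{CWI,BD} assume molecular chaos. They lead in \cite{CWI} to the prediction of a continuous transition, and the simulations of \cite{ZHR} show one whose location does not depend on the speed.

None of these results determines $\pi_N$, for three reasons. First, the limit $t\to\infty$ must now be taken before $N\to\infty$, and the dynamics is not reversible, so no Gibbs formula is available. Second, $f\equiv1$ solves \eqref{kin} for all parameters and remains a possible limit in \cite{GuHe} even if $K>2$. One must show that the agents reject it. Third, under a local rule the torque on each agent keeps fluctuations of order one. We know of no earlier proof of a phase transition for $\pi_N$ with interactions of microscopic range.

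In the statements, $d$ denotes the bounded Lipschitz distance between probability measures.

\begin{theorem}[Phase Transition]\label{thm1}
There are constants $V_1,c_0>0$ and a function $\delta:(0,\infty)\to(0,1]$, all independent of $k$ and $m$, with the following property. Assume one of two conditions.

\noindent{\bf a) Fast agents:} the rule is {\rm(T)}, {\rm(M)} or {\rm(A)}, $V\ge V_1$, and $K\le c_0V^{1/4}$. For rule {\rm(A)}, $c_0$ depends on $\|\Phi\|_\infty$.

\noindent{\bf b) Arbitrary speed:} the rule is {\rm(T)} or {\rm(M)}, $V>0$, and $K\le2+\delta(V)$.

\noindent Then for every $\ep>0$ there is $c>0$ such that, for all large $N$,
\begin{align}\label{conc}
\pi_N\big(d(\mu,\cS)>\ep\big)\le e^{-cN},\qquad
\pi_N\Big(\big||\bM|-r(\widetilde K)\big|>\ep\Big)\le e^{-cN}.
\end{align}
\end{theorem}

For fixed $v$, condition a) reads $\kappa\lesssim\nu^{3/4}$ with $\nu$ small, so it contains the regime of \cite{GuHe}. To treat stronger alignment, we measure order by the squared $H^{-2}$-norm of the momentum field,
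\[
\mathfrak O(\mu):=\sum_{\bq\in\mathbb Z^2}\frac1{(1+|\bq|^2)^2}\Big|\int\bp(\te)e^{-2\pi i\bq\cdot\bx}d\mu\Big|^2\ \ge\ |\bM|^2 .
\]
This is the average over all pairs of $\cos(\te^i-\te^j)$, weighted by a fixed continuous function of $\bx^i-\bx^j$. A typical pair is about $\sqrt N$ interaction ranges apart. We therefore speak of \emph{long-range order} if $\liminf_{N}\EE_{\pi_N}\mathfrak O>0$.

\begin{theorem}[Strong Alignment]\label{thm2}
There is a universal constant $K_1$ such that rule {\rm(T)} has long-range order for all $K\ge K_1$, all $V>0$ and all $k\ge1$.
\end{theorem}

The ranges of the two theorems overlap once $V\geq V_1$ and $c_0V^{1/4}\ge K_1$. We obtain the following phase diagram.

\begin{cor}\label{cor}
In the limit $N\to\infty$, the following statements hold.
\begin{itemize}
\item For rule {\rm(T)}, every $k$ and every $V$, the stationary polarization has a continuous transition at $\kappa=2\nu$, with critical exponent $1/2$.
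\item For rule {\rm(M)}, the same transition occurs at $\Gamma(m)\kappa=2\nu$, provided that $V$ is large in terms of $m$, or $m$ is large in terms of $V$.
\item There is a universal $c_1>0$ such that, if $\min\{\kappa,\nu\}\le c_1v$, then rule {\rm(T)} has long-range order if and only if $\kappa>2\nu$.
\end{itemize}
\end{cor}

Our last theorem is uniform in all parameters. Define the interaction range by $\mathfrak r:=\sqrt{k/N}$ for (T), where $k<N$, and by $\mathfrak r:=\sqrt{(m+1)/N}$ for (M).

\begin{theorem}[Large Domains]\label{thm3}
There is a universal constant $C$ such that, for both local rules, all $K<2$, all $V>0$ and all $N$,
\[
\EE_{\pi_N}|\bM|^2\le\frac C{(2-K)^2}\Big(\frac{\mathfrak r}{\min\{1,V\}}\Big)^{1/6}.
\]
\end{theorem}

\begin{remark}
Place the agents with number density $\varrho$ in a periodic box of side $L\ge v/\nu$. After rescaling, the quotient in parentheses equals $(\nu/v)\sqrt{k/\varrho}$ for {\rm(T)}, and similarly for {\rm(M)}. It does not depend on $L$, so Theorem \ref{thm3} persists in the thermodynamic limit.
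\end{remark}

\begin{remark}
In Theorems \ref{thm1} and \ref{thm2}, the ratio $V$ of persistence length to box size is fixed as $N\to\infty$, although it may be small. We do not prove the order predicted by Toner and Tu \cite{TT} for the thermodynamic limit, in which $V\sim N^{-1/2}$. There the transition is expected to be discontinuous \cite{GC,Martin}. Moreover, Theorem \ref{thm2} yields a macroscopic velocity field but does not show that its mean is nonzero, and the range $2+\delta(V)<K<K_1$ remains open unless $V$ is large.
\end{remark}

The proofs combine three ingredients. We first find a trapping region around $\cS$ for \eqref{kin}. Next, we show that from every initial configuration the agents follow \eqref{kin} outside an exponentially unlikely event. This uses a superexponential estimate in the spirit of Kipnis, Olla and Varadhan \cite{KOV}. Finally, we compare the cost of leaving the trapping region with the cost of entering it, following the method of Freidlin and Wentzell \cite{FW}. Theorem \ref{thm3} adapts the entropy method of \cite{GPV}.

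Section \ref{sec:kin} treats the kinetic equation, and Section \ref{sec:stat} proves the three theorems. Appendix \ref{app:lin} contains the linear estimates, and Appendix \ref{app:der} connects the agents with \eqref{kin}.

\noindent{\bf Notation:} We write $\cP$ for the probability measures on $\Omega\times\mathbb T$. It is compact for the distance $d$, and $d\le\|\cdot\|_1$. The symbol $\dist$ refers to the $L^1$-distance. As in \cite{GuHe}, $\lan f\ran=\int f\,d\bx$ and $f_\nq=f-\lan f\ran$. We set $L^1_\nq=\{w\in L^1:\lan w\ran=0\}$, $z^i=(\bx^i,\te^i)$ and $\bar\bp^i=\sum_jA_{ij}\bp(\te^j)$, so that the drift of $\te^i$ is $K\bar\bp^i\cdot\bp^\perp(\te^i)$. Constants $c,C$ never depend on $N$.

\section{Spatial Homogenization and Stability of the Flocks}\label{sec:kin}
All drifts in this paper are bounded and act in the directions of the noise. Hence Girsanov's theorem gives existence and uniqueness in law. It also gives the following comparison. If two systems have the same initial law and their drifts differ by $\beta^i$, with $\sum_i\int_0^T|\beta^i|^2dt\le B$, then their laws on $[0,T]$ satisfy
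\begin{align}\label{girs}
(\EE'Y)^2\le e^{B/2}\,\EE Y^2,\qquad \operatorname{Ent}(\PP'|\PP)\le B/4 .
\end{align}

We will need a bounded external field $\bb(t)\in\mathbb R^2$, which adds $\bb(t)\cdot\bp^\perp(\te^i)$ to each drift. Let $P_t$ be the semigroup generated by $V\bp\cdot\nabla_\bx+\pa_\te^2$, and let $S_t$ be its adjoint. We read \eqref{kin} in the mild form
\begin{align}\label{mild}
f_t=S_t\mu-\int_0^tS_{t-s}\pa_\te\cJ_s[f_s]\,ds,\qquad \cJ_s[f]:=f\,\big(KU[f]+\bb(s)\big)\cdot\bp^\perp .
\end{align}
By Lemma \ref{lem:free}, $\|S_t\pa_\te\|_{L^1\to L^1}\le C\min\{t,1\}^{-1/2}$. We often combine this with the singular Gr\"onwall lemma: for bounded $y,a\ge0$ on $[0,T]$,
\begin{align}\label{gron}
y(t)\le a(t)+C\int_0^t\frac{y(s)\,ds}{\sqrt{t-s}}\quad\Longrightarrow\quad y(t)\le a(t)+C_T\int_0^t\frac{a(s)\,ds}{\sqrt{t-s}} .
\end{align}

\begin{lem}\label{lem:flow}
The map $f\mapsto fU[f]$ is $L^1$-Lipschitz on probability densities, with constant $4$ for the local rules and $2\|\Phi\|_\infty$ for {\rm(A)}. For each $\mu\in\cP$, equation \eqref{mild} has a unique solution $f_t=\Sigma^\bb_t\mu$ among probability densities. For $t>0$, the map $\Sigma_t^\bb:(\cP,d)\to L^1$ is continuous. It is $L^1$-Lipschitz, locally uniformly in time, and $\sup_{t\ge1}\|f_t\|_2\le C$. These bounds are uniform in $\mu$, in $m$, and in bounded $K$.
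\end{lem}
\begin{proof}
The first claim is clear for (A). For a local rule, the map acts separately at each $\bx$. Its derivative at $g\ge0$, with moments $\rho>0$ and $u$, is
\begin{align}\label{deriv}
w\longmapsto\gamma(\rho)u\,w+\frac g\rho\Big(\gamma(\rho)\big(J[w]-u\rho[w]\big)+\rho\gamma'(\rho)\,u\,\rho[w]\Big).
\end{align}
Since $|u|$, $\gamma$ and $\rho\gamma'$ lie in $[0,1]$, its norm on $L^1(\mathbb T)$ is at most $4$.

Extend the map to $L^1$ by evaluating it at $f_+$, and in case (A) also dividing by $\|f_+\|_1$. The extension is Lipschitz and is bounded pointwise by $C|f|$. The contraction principle gives a unique global solution of \eqref{mild}. It solves a linear Fokker--Planck equation with a bounded angular drift. By It\^o's formula, so does the law of the corresponding diffusion, and the two agree by \eqref{gron}. Hence $f_t$ is a probability density.

Both continuity statements follow from \eqref{gron} with $a(t)=\|S_t(\mu-\mu')\|_1$, since $S_t$ has a smooth kernel. Finally, \eqref{girs} gives $(\int\varphi f_t)^2\le C\sup P_1(\varphi^2)\le C\|\varphi\|_2^2$ for $t\ge1$.
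\end{proof}

We write $\Sigma_t$ when $\bb=0$, which is the case in the rest of this section.

\begin{prop}[Spatial Homogenization]\label{prop:hom}
Under the assumptions of Theorem \ref{thm1}, the following two claims hold.

\noindent{\bf a)} For every $\mu\in\cP$, $\|(\Sigma_t\mu)_\nq\|_1\to0$ as $t\to\infty$.

\noindent{\bf b)} There are $\tau,\ep_0>0$ such that every probability density with $\dist(f,\cS)\le\ep_0$ satisfies
\begin{align}\label{contr}
\|(\Sigma_\tau f)_\nq\|_1\le\tfrac12\|f_\nq\|_1 .
\end{align}
Claim {\bf b)} also holds under the assumptions of Theorem \ref{thm2}.
\end{prop}
\begin{proof}
Since $\cJ[\lan f\ran]$ does not depend on $\bx$, the remainder solves
\begin{align}\label{rem}
f_\nq(t)=S_tf_\nq(0)-\int_0^tS_{t-s}\pa_\te\big(\cJ[f_s]-\cJ[\lan f_s\ran]\big)_\nq\,ds .
\end{align}

\noindent{\bf Step \# 1: Fast agents.}
Let $y(t)=e^{c\sqrt Vt/2}\|f_\nq(t)\|_1$, with $c$ as in \eqref{ED}. By \eqref{rem}, \eqref{ED} and Lemma \ref{lem:flow},
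\[
y(t)\le2y(0)+CKV^{-1/4}\sup_{s\le t}y(s).
\]
If $c_0$ is small, then $y(t)\le4y(0)$. This proves both claims under condition a) of Theorem \ref{thm1}.

\noindent{\bf Step \# 2: Local contraction.}
Take $\tau$ and $K_1$ from Lemma \ref{lem:spec}. We prove \eqref{contr} in two situations:
\begin{itemize}
\item[(i)] the rule is local, $K\le2+\ep_1$ and $\|f-1\|_1\le\ep_1$, where $\ep_1>0$ depends only on $V$;
\item[(ii)] the rule is (T), $K\ge K_1$ is fixed, and $\dist(f,\cS)$ is small.
\end{itemize}
Suppose that this fails. Then there are solutions $f^n$ violating \eqref{contr}, with parameters $K_n,\gamma_n$, such that $f^n(0)\to G$ in $L^1$ and $K_n\gamma_n(1)\to\widetilde K$. In case (i), $G=1$ and $\widetilde K\le2$. In case (ii), $G\in\cS$ and $\widetilde K=K$. Since $G$ is stationary for every $n$, we have $f^n(t)\to G$ for each $t$.

Set $w^n=f^n_\nq/\|f^n_\nq(0)\|_1$. By \eqref{rem},
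\[
w^n(t)=S_tw^n(0)-\int_0^tS_{t-s}\pa_\te\big(\cB^n_sw^n(s)\big)_\nq ds,\qquad
\cB^n_s:=\int_0^1D\cJ\big[\lan f^n_s\ran+\sigma (f^n_s)_\nq\big]d\sigma .
\]
The operators $\cB^n_s$ are uniformly bounded on $L^1$, so the $w^n$ are uniformly bounded on $[0,\tau]$. For fixed $s$, these operators converge strongly to the operator $\cB$ in \eqref{B}. Indeed, along subsequences $f^n_s(\bx,\cdot)\to G$ in $L^1(\mathbb T)$ for almost every $\bx$, and dominated convergence applies in \eqref{deriv}. In case (i) we use here that $u\to0$ and $|\gamma_n(\rho)-\gamma_n(1)|\le|\log\rho|$.

Next, $w^n(s)=S_hw^n(s-h)+O(\sqrt h)$ for $0<h<s$, and $S_h$ is compact. Hence $\{w^n(s)\}_n$ is precompact in $L^1$, and $(\cB^n_s-\cB)w^n(s)\to0$ for every $s>0$. By dominated convergence and \eqref{gron}, $w^n(\tau)-e^{\tau\mathcal L}w^n(0)\to0$. Lemma \ref{lem:spec} now gives $\limsup\|w^n(\tau)\|_1\le1/4$, a contradiction. Case (ii) is the last assertion of the proposition.

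\noindent{\bf Step \# 3: Arbitrary speed.}
Consider a local rule with $K\le2+\delta\le3$, and let $H(f)=\int f\log f$. For $t\ge s\ge1$,
\begin{align}\label{entid}
H(f_t)-H(f_s)=\int_s^t\Big(K\int U\cdot J\,d\bx-\iint\frac{|\pa_\te f|^2}f\,d\bx\,d\te\Big)dt'.
\end{align}
To justify this, mollify in $\bx$, which commutes with the linear part of \eqref{kin}. Since $f$ and $\cJ[f]$ are bounded in $L^2$, the energy estimate gives $\pa_\te f\in L^2$ on $[s,t]$. Apply the chain rule to $(f+\sigma)\log(f+\sigma)$, remove the mollifier, and let $\sigma\downarrow0$.

For a probability density $g$ on $\mathbb T$ with $J[g]=u$, we have
\begin{align}\label{lsi}
\frac12\int\frac{|g'|^2}g\ \ge\ \int g\log g\ \ge\ 2|u|^2-\log I_0(2|u|)\ \ge\ |u|^2+c|u|^4 .
\end{align}
The first inequality is the sharp logarithmic Sobolev inequality on the circle \cite{Weissler}. The second is the entropy inequality for the function $2u\cdot\bp$. The third follows from $I_0(2s)\le e^{s^2}-s^4/4$. We apply \eqref{lsi} to $g=f(\bx,\cdot)/\rho(\bx)$ and use $U\cdot J\le\rho|u|^2$. With $y:=\int\rho|u|\,d\bx$, this gives
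\begin{align}\label{ent}
H(f_t)+c\int_s^ty^4\,dt'\le H(f_s)+\delta(t-s).
\end{align}

Fix $T_0>0$ and $n\in\mathbb N$, assume $\delta nT_0\le1$, and let $t\ge1+nT_0$. Divide $[t-nT_0,t]$ into $n$ equal intervals. Since $0\le H\le C$, on one of them $\int y^4\le C/n$. Call its right endpoint $t_*$. By \eqref{mild}, the bound $\|\cJ[f]\|_1\le3y$ and H\"older's inequality,
\[
\|f_{t_*}-1\|_1\le\sup_{\mu\in\cP}\|S_{T_0}\mu-1\|_1+C(T_0)\,n^{-1/4}=:\eta .
\]
The inequality $s\log s-s+1\le|s-1|^{3/2}$ and the $L^2$-bound give $H(f_{t_*})\le C\eta^{1/2}$. Hence Pinsker's inequality and \eqref{ent} yield
\[
\tfrac12\|f_t-1\|_1^2\le H(f_t)\le C\eta^{1/2}+\delta nT_0 .
\]
Using \eqref{freeconv}, choose $T_0$, then $n$, then $\delta\le\ep_1$, all in terms of $V$, so that $\|f_t-1\|_1\le\ep_1/2$ for $t\ge1+nT_0$. Case (i) of Step 2 now gives claim a). The elements of $\cS$ are stationary, so they too lie within $\ep_1/2$ of $1$. Claim b) follows with $\ep_0=\ep_1/2$.
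\end{proof}

We use the following facts about \eqref{hom}, proved in \cite{FL}. The free energy $F[g]=\int g\log g-\frac{\widetilde K}2|J[g]|^2$ is nonincreasing, and its set of minimizers is $\cS$. The solution issued from a probability measure $g_0$ converges to a point of $\cS$ if $\widetilde K\le2$ or $J[g_0]\ne0$, and it converges to $1$ otherwise.

\begin{lem}[Trapping Region]\label{lem:trap}
Assume claim {\bf b)} of Proposition \ref{prop:hom}. For every small $\ep>0$ there are $T\ge1$ and an open set $W$ of $(\cP,d)$ such that
\[
\cS\subset W,\qquad \Sigma_T\overline W\subset W,\qquad \dist(\Sigma_1\mu,\cS)\le2\ep\quad\text{for all }\mu\in\overline W .
\]
\end{lem}
\begin{proof}
The homogeneous measures with $|J|\ge r/2$ form a compact set. On it, the continuous functions $F[\Sigma_t\,\cdot\,]$, $t\ge1$, decrease to $\min F$, and the convergence is uniform by Dini's theorem. The homogeneous elements of $\Sigma_1\cP$ form a compact subset of $L^1$ on which $F$ is continuous. Hence $\dist(\Sigma_tg,\cS)\to0$ uniformly over homogeneous $g$ with $|J[g]|\ge r/2$.

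Combining this with the Lipschitz bound on finite time intervals, we obtain the following for small $\ep$. Homogeneous solutions starting within $\ep$ of $\cS$ remain within $\ep_0/2$ of it, and are within $\ep/2$ of it at a common time $T\in\tau\mathbb N$, $T\ge1$. Let $Z(\ep,\eta)$ be the set of probability densities with
\[
\dist(\lan f\ran,\cS)\le\ep,\qquad\|f_\nq\|_1\le\eta .
\]
On this set, $\|\Sigma_tf-\Sigma_t\lan f\ran\|_1\le C_T\eta$ for $t\le T$. Choose $\eta\le\ep$ with $C_T\eta\le\min\{\ep,\ep_0\}/4$. Then \eqref{contr} applies at every multiple of $\tau$ up to $T$, and $\Sigma_TZ(\ep,\eta)\subset Z(3\ep/4,\eta/2)$. Let $W$ consist of those $\mu$ for which $\Sigma_1\mu$ satisfies both defining inequalities of $Z(\ep,\eta)$ strictly. The claims follow because $\Sigma_1:\cP\to L^1$ is continuous and commutes with $\Sigma_T$.
\end{proof}

\section{Analysis of the Stationary Law}\label{sec:stat}
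We first check that $\pi_N$ is well defined. Fix $N$. By \eqref{freeconv}, at some time $t$ the law of $N$ noninteracting agents is within $1/4$ of the uniform law in total variation, for every initial configuration. By \eqref{girs}, the transition kernel of \eqref{micro} at time $t$ then gives mass at least some $a_N>0$ to every set of volume at least $1/2$. Any set or its complement has such volume, so any two transition laws are at distance at most $1-a_N$. The kernel is therefore a strict contraction in total variation. This gives existence, uniqueness and convergence. By \eqref{girs} again, $\pi_N$ has a square integrable density.

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Fix a small $\ep$, and take $W,T$ from Lemma \ref{lem:trap}. Let $\PP_z$ be the law of the agents started from the configuration $z$, and let $\mu_t$ be their empirical measure.

\noindent{\bf Step \# 1: Leaving $W$.}
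The compact set $\Sigma_T\overline W$ has positive distance from $\cP\setminus W$. By Proposition \ref{prop:lln}, there is $c_*>0$ such that, for large $N$,
\begin{align}\label{exit}
\PP_z(\mu_T\notin W)\le e^{-c_*N}\qquad\text{whenever }\mu_0\in W .
\end{align}

\noindent{\bf Step \# 2: Entering $W$.}
Let $\mathcal U$ be the set of $\mu\in\cP$ such that $\Sigma^\bb_{nT}\mu\in W$ for some $n\geq1$ and some bounded field with $\int|\bb|^2dt\le c_*$. This set is open and contains $\cS$.

We claim that $1\in\mathcal U$. Apply the field $\bb=(\sqrt{c_*},0)$ during $[0,1]$ only. The solution issued from $1$ is homogeneous and even in $\te$. On $[0,1]$, the first component of its momentum solves
\[
J_1'=-J_1+\big(\widetilde KJ_1+\sqrt{c_*}\big)\int f\sin^2\te\,d\te,\qquad J_1(0)=0 .
\]
Hence $J_1(1)>0$, and the solution subsequently converges to a point of $\cS$. This proves the claim.

Let $\mathcal K\subset\mathcal U$ be compact. Cover it by finitely many closed balls, each of which is mapped into $W$ by one map $\Sigma^\bb_{nT}$ as above. Since $\Sigma_TW\subset W$, we may extend the fields by zero and use a common $n$. By Proposition \ref{prop:lln}, for large $N$ the agents driven by the appropriate field satisfy $\mu_{nT}\in W$ with probability at least $1/2$. Removing the field by \eqref{girs}, we obtain
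\begin{align}\label{entry}
\PP_z(\mu_{nT}\in W)\ge\tfrac14e^{-c_*N/2}\qquad\text{whenever }\mu_0\in\mathcal K .
\end{align}
In the stationary process, the events $\{\mu_0\notin W,\ \mu_{nT}\in W\}$ and $\{\mu_0\in W,\ \mu_{nT}\notin W\}$ have the same probability. By \eqref{exit}, it is at most $ne^{-c_*N}$. Together with \eqref{entry}, this gives
\begin{align}\label{balance}
\pi_N(\mu\in\mathcal K\setminus W)\le4n\,e^{-c_*N/2}.
\end{align}

\noindent{\bf Step \# 3: Proof of Theorem \ref{thm1}.}
Let $\mu\in\cP$. The limit points of the sequence $\Sigma_{jT}\mu$ form a nonempty closed set, which $\Sigma_T$ maps into itself. By Proposition \ref{prop:hom} a), they are homogeneous. By the convergence theorem for \eqref{hom}, this set contains either $1$ or a point of $\cS$. Since $\mathcal U$ is open, $\Sigma_{jT}\mu\in\mathcal U$ for some $j$, and therefore $\mu\in\mathcal U$. Thus \eqref{balance} holds with $\mathcal K=\cP$. By stationarity and Lemma \ref{lem:trap},
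\[
\pi_N\big(d(\mu,\cS)>3\ep\big)\le\pi_N(\mu\notin W)+\sup_z\PP_z\big(d(\mu_1,\Sigma_1\mu_0)>\ep\big).
\]
Both terms are exponentially small. This proves the first estimate in \eqref{conc}. The second follows because $\bM$ is Lipschitz in $\mu$ and has length $r$ on $\cS$.

\noindent{\bf Step \# 4: Proof of Theorem \ref{thm2}.}
Here $1\notin\cS$, so $1\notin\overline W$ for small $\ep$. Let $\Pi$ be any limit point of the laws of $\mu$ under $\pi_N$. Applying \eqref{balance} to a small closed ball around $1$ gives $\Pi(\{1\})=0$. By Proposition \ref{prop:lln} and the continuity of $\Sigma_t$, the measure $\Pi$ is invariant under $\Sigma_t$.

Suppose that $\int\mathfrak O\,d\Pi=0$. Then for $\Pi$-almost every $\mu$, the field $J[\Sigma_t\mu]$ vanishes for almost every $t$. For such $\mu$, \eqref{mild} and \eqref{freeconv} give $\Sigma_t\mu=S_t\mu\to1$. Invariance then forces $\Pi(\{1\})=1$, a contradiction. Since $\mathfrak O$ is continuous and $\cP$ is compact, the theorem follows.
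\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Set $\ep=\mathfrak r/\min\{1,V\}$. We may assume $\ep\le1$. Let $\mathcal C=\frac1N\sum_i\bp(\te^i)\cdot\bar\bp^i$, and let $Q_\ell\ge|\bM|^2$ be the coarse-grained polarization defined in \eqref{Q}.

\noindent{\bf Step \# 1: Entropy balance.}
The argument for \eqref{entid} applies to the stationary Fokker--Planck equation for the density $\pi_N$. It gives
\[
\sum_i\int\frac{|\pa_{\te^i}\pi_N|^2}{\pi_N}=KN\,\EE_{\pi_N}\mathcal C .
\]
By the tensorized form of the first inequality in \eqref{lsi}, the left side is at least $2\mathcal H$. Here $\mathcal H$ is the mean relative entropy of the headings, given the positions, with respect to the uniform law.

Let $\bs$ be a sum of $n$ independent uniform unit vectors, let $\xi$ be a standard Gaussian vector in $\mathbb R^2$, and let $0<\beta<1$. Then
\[
\EE e^{\beta|\bs|^2/n}=\EE\,I_0\big(\sqrt{2\beta/n}\,|\xi|\big)^n\le\EE e^{\beta|\xi|^2/2}=(1-\beta)^{-1}.
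\]
There are $\ell^{-2}$ cells in \eqref{Q}, so the entropy inequality yields
\begin{align}\label{static}
K\,\EE_{\pi_N}\mathcal C\ge\frac{2\mathcal H}N\ge2\beta\,\EE_{\pi_N}Q_\ell-\frac2{N\ell^2}\log\frac1{1-\beta}.
\end{align}

\noindent{\bf Step \# 2: Comparison with independent agents.}
Let $Y=\mathcal C-Q_\ell$ and $0<h\le1$. Start from a configuration $z$, and write $\EE^0_z$ for the dynamics with $K=0$. The entropy inequality, \eqref{girs} and \eqref{mcd} give, for $\lambda>0$,
\[
\lambda\big(\EE_zY(z_h)-\EE^0_zY(z_h)\big)\le Nh+C\lambda^2/N .
\]
Take $\lambda=N\sqrt h$. Under $\EE^0_z$ the agents are independent, and by \eqref{grad} Lemma \ref{lem:loc} applies with $\Lambda=C/(Vh^2)$. Integrating over $z$ with respect to $\pi_N$, we find
\[
\EE_{\pi_N}(\mathcal C-Q_\ell)\le C\Big(\sqrt h+\frac\ell{Vh^2}+\frac{\mathfrak r}\ell\Big).
\]
Choose $h=\ep^{1/3}$, and choose $\ell$ within a factor $2$ of $\mathfrak r\ep^{-1/6}\le1$, with $\ell^{-1}\in\mathbb N$. The right side is then at most $C\ep^{1/6}$, and $(N\ell^2)^{-1}\le C\ep^{1/3}$. Inserting these bounds in \eqref{static} with $\beta=(2+K)/4$ proves the theorem.
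\end{proof}

\appendix
\section{Linear Estimates}\label{app:lin}
\begin{lem}\label{lem:free}
For $t>0$, $P_t$ has a smooth kernel. With a universal constant $C$,
\begin{align}\label{grad}
\|\pa_\te P_t\varphi\|_\infty\le Ct^{-1/2}\|\varphi\|_\infty,\qquad
\|\nabla_\bx P_t\varphi\|_\infty\le\frac{C}{Vt^{2}}\|\varphi\|_\infty,\qquad 0<t\le1 .
\end{align}
There are universal $V_1,c>0$ such that, for $V\ge V_1$, $w\in L^1_\nq$ and $t>0$,
\begin{align}\label{ED}
\|S_tw\|_1\le2e^{-c\sqrt Vt}\|w\|_1,\qquad\|S_t\pa_\te w\|_1\le Ct^{-1/2}e^{-c\sqrt Vt}\|w\|_1 .
\end{align}
\end{lem}
\begin{proof}
We use the Kusuoka--Stroock estimate \cite{Kusuoka}. Consider a generator $X_1^2+X_0$ with $C_b^\infty$ coefficients, and give $X_1$ weight $1$ and $X_0$ weight $2$. If the $C_b^\infty$-module spanned by $X_1$ and all iterated brackets is finitely generated, then each of these fields $X$, of total weight $j$, satisfies $\|XP_t\varphi\|_\infty\le Ct^{-j/2}\|\varphi\|_\infty$ for $t\le1$.

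Lift to the whole space and rescale $\bx$ so that $V=1$. With $X_1=\pa_\te$ and $X_0=\bp\cdot\nabla_\bx$, the fields $\pa_\te$, $\bp^\perp\cdot\nabla_\bx$ and $-\bp\cdot\nabla_\bx$ arise with weights $1$, $3$ and $4$. They form an orthonormal frame. This gives \eqref{grad}, and smoothness follows from H\"ormander's theorem.

For $w\in L^1_\nq$, we have $\int\varphi S_tw=\int(P_t\varphi)_\nq w$. Hence $\|S_tw\|_1\le CV^{-1}t^{-2}\|w\|_1$ for $t\le1$. If $V_1$ is large, the factor is $1/2$ at a time $C'V^{-1/2}\le1$. Iteration gives the first bound in \eqref{ED}. The second follows, with a smaller $c$, from $S_t\pa_\te=S_{t/2}(S_{t/2}\pa_\te)$.
\end{proof}

For $\widetilde K\ge0$, $G\in\cS$ and $u=J[G]$, define
\begin{align}\label{B}
\cB w:=\widetilde K\Big(wu+G\big(J[w]-u\rho[w]\big)\Big)\cdot\bp^\perp,\qquad
\mathcal L:=-V\bp\cdot\nabla_\bx+\pa_\te^2-\pa_\te\cB .
\end{align}

\begin{lem}[Linear Stability]\label{lem:spec}
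There is a universal $K_1>2$ with the following property. Fix $V>0$. Then there is $\tau>0$ such that $\|e^{\tau\mathcal L}\|_{L^1_\nq\to L^1_\nq}\le1/4$ for all $\widetilde K\in[0,2]$. For each fixed $\widetilde K\ge K_1$, there is $\tau>0$ such that the same bound holds for all $G\in\cS$.
\end{lem}
\begin{proof}
Duhamel's formula defines a strongly continuous semigroup. For each $t>0$ it depends continuously in norm on $(\widetilde K,G)$, and it is compact because $e^{t\mathcal L}=S_he^{(t-h)\mathcal L}+O(\sqrt h)$. The parameter sets are compact, so it suffices to exclude eigenvalues with $\Re\lambda\ge0$. Projecting on a Fourier mode, we must show that
\begin{align}\label{eig}
(\lambda+i\xi\cdot\bp)w=w''-(\cB w)',\qquad \Re\lambda\ge0,\quad\xi\in\mathbb R^2\setminus\{0\},
\end{align}
has no nonzero smooth solution $w(\te)$.

\noindent{\bf Step \# 1: The disordered state.}
For $\widetilde K\le2$, the right side of \eqref{eig} is $w''+\widetilde KJ[w]\cdot\bp$. This operator multiplies the angular modes $n=\pm1$ by $\widetilde K/2-1$ and all others by $-n^2$, so it is symmetric and nonpositive. Pairing \eqref{eig} with $w$ shows that $w$ is in its kernel. Then $(\lambda+i\xi\cdot\bp)w=0$, and $w=0$.

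\noindent{\bf Step \# 2: Setup for the flocks.}
Write $K$ for $\widetilde K$. After a rotation, $G=e^{a\cos\te}/I_0(a)$, where $a=Kr\to\infty$ as $K\to\infty$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(G\,d\te)$, and set
\[
\mathsf L:=-(aG)^{-1}\pa_\te G\pa_\te,\qquad \cD(\phi,\psi):=(\mathsf L\phi,\psi)=a^{-1}(\phi',\psi').
\]
Let $\sigma=\|\cos\te-r\|$. Integration by parts gives $K\|\sin\te\|^2=1$. Hence
\[
1,\qquad e_1:=(\cos\te-r)/\sigma,\qquad e_2:=\sqrt K\sin\te
\]
are orthonormal. Write $w=G\phi$ and $\phi=z_0+ze_2+\zeta$, with $\zeta\perp1,e_2$. Equation \eqref{eig} becomes
\begin{align}\label{eig2}
\Theta\phi=-\mathsf L\chi,\qquad\chi:=\zeta-K\sigma^2(\zeta,e_1)e_1 .
\end{align}
Here $\Theta=(\lambda+i\xi\cdot\bp)/a=\lambda_0+i\lambda_1e_1+i\lambda_2e_2$ is not identically zero, $\Re\lambda_0\ge0$, and $\lambda_1,\lambda_2$ are real.

In the variable $y=\sqrt a\,\te$, $|\te|\le\pi$, the measure $G\,d\te$ converges to the standard Gaussian under a uniform Gaussian bound. Laplace's method gives $1-r\sim1/(2a)$ and $\sigma^2\sim1/(2a^2)$. Therefore $K\sigma^2\to0$, $e_2\to y$ and $e_1\to(1-y^2)/\sqrt2$. The functions $e_j$ and their first two $y$-derivatives are bounded by $C(1+y^2)$, and $\mathsf L=-\pa_y^2+\sqrt a\sin(y/\sqrt a)\pa_y$.

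We also have the uniform Poincar\'e inequality $\|\zeta\|^2\le C\cD(\zeta,\zeta)$. Indeed, $\cos s-\cos t\ge2(t-s)^2/\pi^2$ for $0\le s\le t\le\pi$, so $B:=\sup_s\int_s^\pi G\int_0^sG^{-1}\le C/a$. The weighted Hardy inequality \cite{Muck} states that $\int_0^\pi|\zeta-\zeta(0)|^2G\le CB\int_0^\pi|\zeta'|^2G$. The same holds on $[-\pi,0]$, and $\|\zeta\|\le\|\zeta-\zeta(0)\|$.

\noindent{\bf Step \# 3: Estimate of $\zeta$.}
Below, $o(1)$ refers to $a\to\infty$ and is uniform in $\Theta$. By the Poincar\'e inequality, $\Re\cD(\chi,\zeta)\ge(1-o(1))\cD(\zeta,\zeta)$. Pairing \eqref{eig2} with $\phi$ and taking real parts, we get
\begin{align}\label{zeta1}
c\|\zeta\|^2\le\big|\Re\big(\bar z\,\cD(\chi,e_2)\big)\big| .
\end{align}
We bound the right side in two ways. Since $\mathsf Le_2=(a^{-1}+r+\sigma e_1)e_2$ and $\chi\perp e_2$, it is at most $C\sigma|z|\|\zeta\|$.

For the second bound we use the generalized collision invariant of Degond and Motsch \cite{DM}. It is the odd periodic function $\psi$ with
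\[
\psi'=\sqrt K\big(1-e^{-a\cos\te}/I_0(a)\big),\qquad\text{so that}\quad\mathsf L\psi=e_2 .
\]
It is concave on $[0,\pi]$, so $|\psi|\le\sqrt K|\te|$. Moreover $\psi\to y$ pointwise. Hence the odd real function $e_*:=e_2-\psi/(\psi,e_2)$ is orthogonal to $e_2$ and is $o(1)$ in $L^4(G\,d\te)$. Since $\cD(\chi,\psi)=(\chi,e_2)=0$, equation \eqref{eig2} and parity give
\[
\cD(\chi,e_2)=\cD(\chi,e_*)=-(\Theta\phi,e_*)=-i\lambda_1z\,(e_1e_2,e_*)-(\Theta\zeta,e_*).
\]
The first term does not contribute to \eqref{zeta1}. The second is $o(1)\|\Theta\|\|\zeta\|$ by H\"older's inequality. The two bounds together give
\begin{align}\label{zeta2}
\|\zeta\|\le o(1)\min\{1,\|\Theta\|\}\,|z| .
\end{align}

\noindent{\bf Step \# 4: Conclusion.}
Let $g=\Theta(z_0+ze_2)$ and $s=|z_0|+|z|$. By \eqref{eig2}, $g=-\Theta\zeta-\mathsf L\chi$. Pairing with $g$ and using \eqref{zeta2},
\[
\|g\|^2\le\|\zeta\|\|\Theta g\|+\|\chi\|\|\mathsf Lg\|\le C\|\zeta\|(1+\|\Theta\|)\|\Theta\|s\le o(1)\|\Theta\|^2s^2 .
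\]
On the other hand, $\|g\|\ge c\|\Theta\|s$ for large $a$. To see this, normalize $\|\Theta\|=s=1$. Then $\|g\|$ converges, uniformly in the coefficients, to the Gaussian $L^2$-norm of a product of two nonzero polynomials, and this norm has a positive minimum. Hence $s=0$ once $a$ exceeds a universal constant. By \eqref{zeta2}, $\zeta=0$ as well.
\end{proof}

The case $\widetilde K=0$, together with the heat equation for the $\bx$-average, shows that for every $V>0$,
\begin{align}\label{freeconv}
\lim_{t\to\infty}\sup_{\mu\in\cP}\|S_t\mu-1\|_1=0 .
\end{align}

\section{Derivation of the Kinetic Model with Exponential Bounds}\label{app:der}
For a Borel vector field $\phi$ on $\Omega\times\mathbb T$ with $|\phi|\le1$, set $Y_\phi=\frac1N\sum_i\phi(z^i)\cdot\bar\bp^i$. In particular, $\mathcal C=Y_\bp$. For $\ell^{-1}\in\mathbb N$, divide $\Omega$ into square cells $D$ of side $\ell$. Let $n_D$ be the number of agents in $D$, let $\bs_D$ be the sum of their vectors $\bp(\te^i)$, and define
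\begin{align}\label{Q}
Q_\ell:=\frac1N\sum_{D:\,n_D>0}\frac{|\bs_D|^2}{n_D}.
\end{align}

\begin{lem}\label{lem:bd}
Outside a null set of configurations, changing one agent changes $Y_\phi$ and $Q_\ell$ by at most $C/N$. For the local rules, $C$ is universal.
\end{lem}
\begin{proof}
The claim is clear for $Y_\phi$ under (A). It holds for $Q_\ell$ because $|\bs|^2/n$ is Lipschitz on the cone $|\bs|\le n$. For the local rules we use the cone argument of Stone \cite{Stone}. Lift all positions to their images closest to $\bx^l$, and divide the plane into six half-open sectors of angle $\pi/3$ at $\bx^l$. Under (T), only the $k$ closest agents of each sector can have $l$ as a neighbor. Under (M), the neighbors of $l$ in one sector are neighbors of each other. In both cases $\sum_iA_{il}\le6$. If $z^l$ is changed, with new weights $A'$, then for $i\ne l$ the vector $\bar\bp^i$ changes by at most $2(A_{il}+A'_{il})$. Summing over $i$ proves the claim.
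\end{proof}

Let $Y$ be an observable with this property, and let the agents be independent with absolutely continuous laws. The bounded differences inequality \cite{McD} then gives
\begin{align}\label{mcd}
\log\EE e^{\lambda(Y-\EE Y)}\le C\lambda^2/N,\qquad\lambda\in\mathbb R .
\end{align}

\begin{lem}[Local Equilibrium]\label{lem:loc}
Let the $z^i$ be independent, with densities $q_i$ satisfying $\|\nabla_\bx q_i\|_1\le\Lambda$, and let $f=\frac1N\sum_iq_i$. For the local rules, with a universal $C$,
\[
\Big|\EE Y_\phi-\int f\,\phi\cdot U[f]\Big|\le C\Big(\Lambda\ell+\frac{\mathfrak r}\ell\Big),\qquad
\EE(\mathcal C-Q_\ell)\le C\Big(\Lambda\ell+\frac{\mathfrak r}\ell\Big).
\]
For rule {\rm(A)}, the first quantity is at most $\|\Phi\|_\infty/N$.
\end{lem}
\begin{proof}
Under (A), the difference consists of the diagonal terms. Consider a local rule. Replace each $q_i$ by its $\bx$-average over cells, which changes it by at most $C\Lambda\ell$ in $L^1$. By Lemma \ref{lem:bd}, applied to one agent at a time, and by Lemma \ref{lem:flow}, all quantities in the statement change by at most $C\Lambda\ell$. We may thus assume the following: given the $\sigma$-algebra $\mathcal G$ generated by the headings and the cell labels, the positions are independent and uniform in their cells.

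Fix a cell $D$, an agent $i$ in it, and write $n=n_D$, $\bs=\bs_D$, $U_D=\gamma\big(n/(N\ell^2)\big)\bs/n$. We claim that
\begin{align}\label{cell}
\EE\Big[\,\big|\EE[\bar\bp^i|\mathcal G,\bx^i]-U_D\big|\ \Big|\ \mathcal G\Big]\le
\begin{cases}C\sqrt{k/n}&\text{for (T)},\\ C(R/\ell+1/n)&\text{for (M)}.\end{cases}
\end{align}
Let $t\ell$ be the distance from $\bx^i$ to $\pa D$. The density of $t$ is at most $4$. We also note that a binomial variable $B$ with parameters $(n-1,q)$ satisfies
\[
\EE\frac1{B+1}=\int_0^1(1-qs)^{n-1}ds\le\frac1{nq}.
\]

For (T), we may assume $n>k$. By exchangeability, the mean of $\bp$ over the $k$ nearest agents \emph{within $D$} has conditional expectation $(\bs-\bp(\te^i))/(n-1)=U_D+O(1/n)$. This mean equals $\bar\bp^i$ unless the disc of radius $t\ell$ around $\bx^i$ contains fewer than $k$ other agents. That event has probability at most $\min\{1,k/(\pi nt^2)\}$, whose average in $t$ is at most $C\sqrt{k/n}$.

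For (M), we may assume $n\ge2$, and $t\ell>R$ outside an event of probability $4R/\ell$. The number $B$ of neighbors is then binomial with $q=\pi R^2/\ell^2$, and
\[
\EE[\bar\bp^i|\mathcal G,\bx^i]=\EE\Big[\frac B{B+1}\Big]\frac{\bs-\bp(\te^i)}{n-1}.
\]
Since $|(1-s)^{n-1}-e^{-ns}|\le C/n$ on $[0,1]$, formula \eqref{Gamma} shows that the first factor is $\Gamma(nq)+O(1/n)$. As $nq=mn/(N\ell^2)$, this proves \eqref{cell}.

By the Cauchy--Schwarz inequality, $\sum_D\sqrt{n_D}\le\sqrt N/\ell$. Hence replacing $\bar\bp^i$ by $U_D$ in $\EE Y_\phi$ costs at most $C\mathfrak r/\ell$. For $\phi=\bp$, this proves the second estimate, because $\gamma\le1$.

On $D$, the field $U[f]$ is given by the formula for $U_D$ with $(n,\bs)$ replaced by $(\EE n,\EE\bs)$. The function $nU_D$ is Lipschitz on the cone $|\bs|\le n$. Therefore, by independence,
\[
\EE\big[n\,|U_D-U[f]|\big]\le C\,\EE\big(|n-\EE n|+|\bs-\EE\bs|\big)\le C\sqrt{\EE n}.
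\]
Replacing $U_D$ by $U[f]$ thus costs at most $C/(\ell\sqrt N)$, and the first estimate follows.
\end{proof}

\begin{prop}\label{prop:lln}
Fix any of the three rules, $K,V,T,\ep>0$, and a bounded field $\bb$. There is $c>0$ such that, for all large $N$, the agents driven by $\bb$ satisfy
\[
\sup_z\PP^\bb_z\big(d(\mu_T,\Sigma^\bb_T\mu_0)>\ep\big)\le e^{-cN}.
\]
\end{prop}
\begin{proof}
Let $\eta>0$ and $h\in(0,1/2)$ be small. The constants $C$ below do not depend on them or on $z$. Let $\PP^0$ be the law of the agents with $K=0$ and $\bb=0$. For $t\le T+1$, define
\[
f^h_t:=S_{\min\{t,h\}}\,\mu_{(t-h)_+},\qquad
\mathcal R_t:=f^h_t-S_t\mu_0+\int_0^tS_{t-s}\pa_\te\cJ_s[f^h_s]\,ds .
\]
We always have $\|\mathcal R_t\|_1\le C$, and $\|\mathcal R_t\|_1\le C\sqrt h$ for $t\le h$.

\noindent{\bf Step \# 1: Decomposition of the residual.}
Fix $t>h$ and a function $\psi$ with $|\psi|\le1$. For $s\le t-h$, set
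\[
\phi_s:=\bp^\perp\pa_\te P_{t-s}\psi,\qquad Y_s(z):=\frac1N\sum_i\phi_s(z^i)\cdot\big(K\bar\bp^i+\bb(s)\big).
\]
By \eqref{grad}, $|\phi_s|\le C(t-s)^{-1/2}$. It\^o's formula gives
\begin{align}\label{ito}
\int P_h\psi\,d\mu_{t-h}=\int P_t\psi\,d\mu_0+\int_0^{t-h}Y_s(z_s)\,ds+\mathcal M ,
\end{align}
where $\mathcal M$ is a stochastic integral with quadratic variation at most $C|\log h|/N$. Hence
\begin{align}\label{mart}
\PP^\bb_z(|\mathcal M|>\eta)\le2\exp\{-N\eta^2/(C|\log h|)\}.
\end{align}
Define the following functionals of the path, with $\Xi=0$ if $t\le2h$:
\[
\bar Y_s:=\EE^0_{z_{s-h}}\big[Y_s(z_h)\big],\qquad \xi_s:=Y_s(z_s)-\bar Y_s,\qquad \Xi:=\int_h^{t-h}\xi_s\,ds .
\]
In the expectation defining $\bar Y_s$, the agents are independent and their mean density is $f^h_s$. By \eqref{grad} and translation invariance, Lemma \ref{lem:loc} applies with $\Lambda=C/(Vh^2)$. Taking $\ell\approx N^{-1/4}$, we see that $\bar Y_s-\int\cJ_s[f^h_s]\,\pa_\te P_{t-s}\psi\to0$ as $N\to\infty$, uniformly in $s,t,\psi$ and the path. Consequently,
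\begin{align}\label{resid}
\int\psi\,\mathcal R_t=\mathcal M+\Xi+O(\sqrt h)+o_N(1).
\end{align}
The term $O(\sqrt h)$ accounts for the intervals $[0,h]$ and $[t-h,t]$.

\noindent{\bf Step \# 2: The superexponential estimate.}
We write $\Xi=h^{-1}\int_0^h\big(h\sum_j\xi_{\sigma+jh}\big)d\sigma$, where the sum runs over $\sigma+jh\in[h,t-h]$. For fixed $\sigma$, the terms are martingale differences under $\PP^0$, and \eqref{mcd} applies conditionally to each of them. By Jensen's inequality in $\sigma$,
\[
\log\EE^0_ze^{\lambda\Xi}\le\sup_\sigma\frac{C\lambda^2h^2}N\sum_j\frac1{t-\sigma-jh}\le\frac{C\lambda^2h|\log h|}N .
\]
The Chernoff bound and \eqref{girs} then give
\[
\PP^\bb_z(|\Xi|>\eta)\le2\exp\Big\{CN-\frac{N\eta^2}{Ch|\log h|}\Big\}.
\]
We now fix $h\le\eta^2$ so small that this is at most $2e^{-N}$.

\noindent{\bf Step \# 3: Conclusion.}
By \eqref{ito} and \eqref{grad}, $\mathcal M+\Xi$ is, path by path, a linear functional of $P_h\psi$ bounded by $C\|P_h\psi\|_\infty$. The set $\{P_h\psi:|\psi|\le1\}$ is uniformly Lipschitz, so it has a finite $\eta$-net in the uniform norm that does not depend on $N$ or $t$. A union bound, \eqref{mart} and \eqref{resid} give some $c>0$ such that, for large $N$,
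\[
\sup_z\sup_{t\le T+1}\PP^\bb_z\big(\|\mathcal R_t\|_1>C\eta\big)\le e^{-cN}.
\]
By Fubini's theorem and Markov's inequality, outside an exponentially unlikely event the bound $\|\mathcal R_t\|_1\le C\eta$ holds at $t=T+h$ and fails only on a set of times of measure at most $\eta^2$. In that case Lemma \ref{lem:flow} and \eqref{gron} yield
\[
\|f^h_{T+h}-\Sigma^\bb_{T+h}\mu_0\|_1\le C\eta .
\]
Finally, $f^h_{T+h}=S_h\mu_T$. A diffusion with bounded drift moves a mean distance at most $C\sqrt h$ in time $h$. Hence $d(\mu_T,\Sigma^\bb_T\mu_0)\le C\eta$, and we choose $\eta$ with $C\eta\le\ep$.
\end{proof}

\end{document}
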